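\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\CS}{\mathcal S}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\CT}{\mathcal T}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\fo}{\mathfrak o}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Transfer operators for Rankin--Selberg varieties]{Transfer operators for the Rankin--Selberg varieties in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F72, 22E50}
\keywords{Rankin--Selberg integrals, Kloosterman integrals, relative trace formula, transfer operators}

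\begin{document}

\begin{abstract}
Sakellaridis has asked for explicit operators that carry the relative trace formula of a spherical variety to a Kuznetsov formula, and has constructed them in rank one. We construct such operators for the Rankin--Selberg varieties of $\GL_n\times\GL_n$ and $\GL_n\times\GL_{n-1}$, for every $n$ and over every local field. The operator runs a Euclidean algorithm on a pair of polynomials and applies a Bessel transform of $\GL_2$ over an \'etale algebra between consecutive steps. At non-archimedean places we prove the identity of relative characters and the fundamental lemma for the whole spherical Hecke algebra. Under support conditions at finitely many places we also prove a Poisson summation formula.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A period of automorphic forms can be averaged over the spectrum in two ways. One is the relative trace formula of the underlying spherical variety. The other is a Kuznetsov formula into which the associated $L$-value has been inserted. Sakellaridis's relative version of ``beyond endoscopy'' proposes to compare their geometric sides. Such a comparison cannot be made orbit by orbit, and it leads to the following problem (see \cite{S-rank1,S-ICM}).

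\begin{problem}[Sakellaridis]\label{prob}
Given a spherical variety, find an explicit operator from its orbital integrals to an enlarged space of Kloosterman integrals. The operator should match relative characters, satisfy the fundamental lemma for the Hecke algebra, and be built from Fourier transforms, so that a Poisson summation formula can be proved for it directly.
\end{problem}

Sakellaridis treated the torus period on $\mathrm{PGL}_2$ in \cite{S-BE}, the local transfer for varieties of rank one in \cite{S-rank1}, and further cases of low rank in \cite{S-Hankel}. In this article we treat the two families of varieties behind the Rankin--Selberg integrals of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}, in all ranks.

We first describe the two sides. Let $F$ be a local field, $\psi$ a nontrivial additive character, $\chi_1,\chi_2$ quasi-characters of $F^\times$, and $\omega=\chi_1\chi_2$. Put $G_n=\GL_n(F)$, and write $F_n$ and $F^n$ for row and column vectors. The group $H_n=G_n\times G_n$ acts on $X_n=G_n\times G_n\times F_n\times F^n$ by
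\[
(x,y,v,w)(g_1,g_2)=(g_1^{-1}xg_2,\ g_1^{-1}yg_2,\ vg_1,\ g_2^{-1}w).
\]
The regular orbits are parametrized by
\[
C_n=\{(Q,R)\in F[t]^2:\ Q\text{ monic of degree }n,\ Q(0)\ne0,\ \deg R<n,\ \gcd(Q,R)=1\}.
\]
A Schwartz function $\Phi$ on $X_n$ has orbital integrals $\CO(\Phi)$, twisted by $\chi_1,\chi_2$; see \eqref{eq-O}. They form a space $\CS(C_n)$ of functions on $C_n$.

Let $T_n$ be the diagonal torus. For a Schwartz function $\varphi$ on $G_n\times G_n$, let $\Omega(\varphi)$ be its Kloosterman integral, a function on $T_n\times T_n$. Inserting two Rankin--Selberg integrals into the Kuznetsov formula replaces $\Omega(\varphi)$ by the function $\CK(\Phi)$ of \eqref{eq-K}. We denote the space of these functions by $\CS^{\mathrm{Kl}}_n$.

Our operator has two ingredients. The first is the Bessel transform $\CB_j$ on $\CS(C_j)$. For separable $Q$ it acts on the variable $R\in(F[t]/Q)^\times$, and it is the action of the Weyl element in the Kirillov model of a principal series of $\GL_2(F[t]/Q)$. It is a composite of two Fourier transforms (\S\ref{ss-bessel}). The second is a change of variables. For $\alpha,\beta\in F^\times$ and a function $f$ on $C_j$, define a function on $C_{j-1}$ by
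\begin{equation}\label{eq-D}
D_{\alpha,\beta}f(Q,R)=\big(\omega(\alpha)|\alpha|\big)^{1-j}f\big((t-\alpha/\beta)Q-\alpha tR,\ \beta(Q-\alpha R)\big).
\end{equation}
Here $C_0$ is the single point $(1,0)$. For $a=\diag(a_1,\dots,a_n)$ and $b=\diag(b_1,\dots,b_n)$, set
\begin{equation}\label{eq-T}
\CT f(a,b)=\prod_{j=1}^n|b_j|^{n-j}\cdot D_{a_1,b_1}\CB_1D_{a_2,b_2}\CB_2\cdots\CB_{n-1}D_{a_n,b_n}f.
\end{equation}

\begin{theorem}\label{thm-main}
Let $n\ge1$. The operator $\CT$ is well defined on $\CS(C_n)$, and the following statements hold.
\begin{enumerate}
\item For every Schwartz function $\Phi$ on $X_n$ we have $\CT\CO(\Phi)=\CK(\Phi)$. The map $\CT:\CS(C_n)\to\CS_n^{\mathrm{Kl}}$ is bijective.
\item If $\chi_1,\chi_2$ are unitary, then
\[
\int_{C_n}|f(Q,R)|^2\frac{dQ\,dR}{|Q(0)\,\mathrm{Res}(Q,R)|}=\int_{T_n\times T_n}|\CT f(a,b)|^2\prod_j|a_j|^{2j-2}|b_j|^{2j-2n}\frac{da_j\,db_j}{|a_jb_j|}.
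\]
\item Let $F$ be non-archimedean, with residue field of order $q$. Then $\CS_n^{\mathrm{Kl}}$ contains every $\Omega(\varphi)$. For each $\Phi$ there are $\varphi_m\in C_c^\infty(G_n\times G_n)$, supported on $|\det x|=q^{-m}$ and zero for $m\ll0$, such that $\CT\CO(\Phi)=\sum_m\Omega(\varphi_m)$ and
\[
\sum_m J_{\sigma,\tau}(\varphi_m)q^{-ms}=I_{\sigma,\tau}(s,\Phi)\qquad(\mathrm{Re}\,s\gg0)
\]
for all irreducible generic representations $\sigma,\tau$ of $G_n$. Here $J_{\sigma,\tau}$ is the Bessel distribution and $I_{\sigma,\tau}$ is the Rankin--Selberg relative character \eqref{eq-I}.
\item Suppose in addition that $\psi,\chi_1,\chi_2$ are unramified, and let $\fo$ be the ring of integers. Let $L_m$ be the spherical functions on $G_n\times G_n$ whose Satake transforms satisfy
\[
\sum_{m\ge0}\widehat{L}_m(\sigma,\tau)q^{-ms}=L(s+\tfrac12,\sigma\times\tau\chi_1)\,L(s+\tfrac12,\sigma\times\tau\chi_2).
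\]
Then for every $\varphi$ in the spherical Hecke algebra of $G_n\times G_n$,
\[
\CT\CO(\varphi\otimes1_{\fo_n}\otimes1_{\fo^n})=\sum_{m\ge0}\Omega(L_m*\varphi).
\]
\end{enumerate}
\end{theorem}

Parts (1) and (2) are proved in \S\ref{ss-end}. Given (1), part (3) follows from Propositions \ref{prop-char} and \ref{prop-standard}, and part (4) from Proposition \ref{prop-unram}. Setting $b_n=1$ in \eqref{eq-T} gives the transfer operator for the variety $\GL_{n-1}\backslash(\GL_n\times\GL_{n-1})$; see Theorem \ref{thm-corank}.

\begin{remark}
For $\GL_2\times\GL_1$ the operator contains a single Bessel transform over $F$. This is the shape of the operator in \cite{S-BE}. Our normalization inserts the square of a Rankin--Selberg $L$-value when $\chi_1=\chi_2$. The Ichino--Ikeda normalization inserts the product of that value with its dual, and the two differ by a gamma factor, by the local functional equation.
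\end{remark}

The factorization \eqref{eq-T} gives a Poisson summation formula without any spectral decomposition on $\GL_n$. It also shows that $\CT$ depends on $\chi_1,\chi_2$ only through the principal series $\pi=\mathrm{Ind}(\chi_1,\chi_2)$. As a result, the global formula does not require the two characters to be automorphic.

\begin{theorem}[see Theorem \ref{thm-global}]\label{thm-intro-global}
Let $k$ be a global field. Suppose that $\chi_1,\chi_2$ are unitary Hecke characters, or that $k$ is a function field and $\pi=\otimes_v\mathrm{Ind}(\chi_{1,v},\chi_{2,v})$ is a unitary cuspidal representation. If $f=\otimes_vf_v$ is admissible in the sense of \S\ref{s-global}, then
\[
\sum_{z\in C_n(k)}f(z)=\sum_{a_n,b_n\in k^\times}\cdots\sum_{a_1,b_1\in k^\times}\CT f(a,b).
\]
\end{theorem}

By Theorem \ref{thm-main}(4), the $L$-value inserted on the right is the triple product $L(\frac12,\pi\times\sigma\times\tau)$.

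Our proof combines two known inductions. Jacquet \cite{J-smooth} expresses Kloosterman integrals on $\GL_n$ through those on $\GL_{n-1}$ by a partial Fourier transform. The integrals $\CO(\Phi)$ are those of Jacquet and Rallis \cite{JR} at a split place. Their partial Fourier transforms were studied by Zhang \cite{Zhang}, and Beuzart-Plessis \cite{BP} combined the Weil representation with descent along a non-isotropic vector. We show that the two inductions can be run on the same slice, where they differ by exactly one Weyl element. That element acts on orbital integrals through the Kirillov model of \cite{JL}.

We do not describe $\CS_n^{\mathrm{Kl}}$ by germ expansions, we prove the character identity only at non-archimedean places, and we do not compute the boundary terms that admissibility removes from Theorem \ref{thm-intro-global}.

Sections \ref{s-orbital} and \ref{s-kloosterman} set up the orbital integrals and the Kloosterman integrals. The local comparison is carried out in \S\ref{s-proof}, and the global one in \S\ref{s-global}.

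\section{The orbital integrals}\label{s-orbital}

\subsection{Notation}
Let $N_n$ and $N_n^-$ be the upper and lower unipotent subgroups of $G_n$. Put $\psi(u)=\psi(\sum u_{i,i+1})$ on $N_n$ and $\psi(u^-)=\psi(\sum u^-_{i+1,i})$ on $N_n^-$. Let $U_n=N_n\times N_n^-\subset H_n$ and $e=e_n=(0,\dots,0,1)$. We embed $G_{n-1}$ in the upper left corner of $G_n$. The field $F$ has its self-dual measure, and vector spaces and unipotent groups have product measures. We fix a Haar measure on $G_n$, with $\GL_n(\fo)$ of volume $1$ if $F$ is non-archimedean. Define a character of $H_n$ by
\[
\nu(g_1,g_2)=\chi_1(\det g_1)\chi_2(\det g_2)^{-1}|\det g_1/\det g_2|^{1/2}.
\]

Except in the notation $\CS(C_n)$, the letter $\CS$ denotes Schwartz functions. These are the locally constant functions of compact support if $F$ is non-archimedean, and the Schwartz functions on a Nash manifold otherwise. In the non-archimedean case ``rapidly decreasing'' means compactly supported. Schwartz functions restrict to Schwartz functions on closed submanifolds. We also use the following fact.
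\begin{itemize}
\item[(P)] If $Z\to Y$ is a principal bundle (a Nash bundle, if $F$ is archimedean), then integration along the fibres maps $\CS(Z)$ onto $\CS(Y)$.
\end{itemize}
It is elementary in the non-archimedean case. For the archimedean case see \cite[Appendix B]{AG}.

\subsection{Invariants}
For $\xi=(x,y,v,w)\in X_n$ put $M=xy^{-1}$ and $M'=y^{-1}x$. The polynomials
\[
Q=\det(t-M),\qquad R=v\,\mathrm{adj}(t-M)\,yw
\]
are $H_n$-invariant. We have $R/Q=\sum_{i\ge0}m_it^{-i-1}$ with $m_i=vM^iyw$. In particular $m_0=vyw$ and $m_1=vxw$.

Let $K^+(\xi)$ be the matrix with rows $vM^{n-1},\dots,vM,v$, and $K^-(\xi)$ the matrix with columns $M'^{\,n-1}w,\dots,M'w,w$. Under $(g_1,g_2)$ they become $K^+g_1$ and $g_2^{-1}K^-$. Put $\Delta^\pm=\det K^\pm$, and call $\xi$ regular if $\Delta^+\Delta^-\ne0$. For regular $\xi$ define
\[
\kappa(\xi)=\chi_1(\Delta^+)\chi_2(\Delta^-)|\Delta^+\Delta^-|^{1/2},\qquad\text{so that}\quad\kappa(\xi h)=\kappa(\xi)\nu(h).
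\]

Let $Q$ be monic of degree $n$ with $Q(0)\neq0$. Let $A=F[t]/(Q)$, with norm $\Nm$, and let $\ell:A\to F$ be the coefficient of $t^{n-1}$. In the basis $1,t,\dots,t^{n-1}$ the form $\ell(zz')$ has determinant $\epsilon_n=(-1)^{n(n-1)/2}$. We identify $F^n$ with $A$ by this basis, and $F_n$ with $A$ by this form. The resulting measure on $A$ is self-dual for $\psi_Q=\psi\circ\ell$. For $v,w\in A$ put $\xi_Q(v,w)=(t,1,v,w)$, where $t$ acts by multiplication. This point has $m_i=\ell(vwt^i)$, and
\begin{equation}\label{eq-model}
R=vw,\qquad\Delta^+=\Nm\,v,\qquad\Delta^-=\epsilon_n\Nm\,w.
\end{equation}
The matrix $K^+yK^-=(m_{2n-i-j})_{i,j}$ depends only on $(Q,R)$. Hence \eqref{eq-model} gives, for every $\xi$,
\begin{equation}\label{eq-res}
\Delta^+\Delta^-\det y=\epsilon_n\Nm\,R=\epsilon_n\mathrm{Res}(Q,R).
\end{equation}
So $\xi$ is regular exactly when $(Q,R)\in C_n$. A regular $\xi$ is conjugate to $\xi_Q(R,1)$: first make $y=1$, and then use the cyclic vector $w$. Thus the fibre over a point of $C_n$ is one free orbit, and $(K^+,K^-)$ identifies it with $G_n\times G_n$.

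For $\Phi\in\CS(X_n)$ and $z\in C_n$, choose $\xi$ over $z$ and set
\begin{equation}\label{eq-O}
\CO(\Phi)(z)=\int_{H_n}\Phi(\xi h)\kappa(\xi h)\,dh.
\end{equation}

\begin{lemma}\label{lem-O}
The integral \eqref{eq-O} converges absolutely and is continuous in $z$. There is $c\geq0$ such that $|\mathrm{Res}(Q,R)|^c\,|\CO(\Phi)(Q,R)|$ is bounded by a rapidly decreasing function of the coefficients of $Q$ and $R$.
\end{lemma}
\begin{proof}
Use $(K^+,K^-)$ as variables of integration. Their entries, and the coefficients of $Q$ and $R$, are regular functions on $X_n$. By \eqref{eq-res}, so are the entries of $\mathrm{Res}(Q,R)(K^\pm)^{-1}$. Any fixed power of the norm of $(K^+,K^-)$ in $G_n\times G_n$ is therefore bounded by a power of the norm of $\xi$ times a fixed power of $|\mathrm{Res}(Q,R)|^{-1}$. The assertions follow from the decay of $\Phi$ and dominated convergence.
\end{proof}

When all data are unramified, we write $\Phi_n^0$ for the characteristic function of $X_n(\fo)$, and $f_n^0=\CO(\Phi_n^0)$.

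\subsection{Bessel transforms}\label{ss-bessel}
Let $Q$ be separable. We regard characters of $F^\times$ as characters of $A^\times$ through $\Nm$. For $\phi\in\CS(A\times A)$ put
\begin{align*}
W_\phi(R)&=\chi_1(R)|R|^{1/2}\int_{A^\times}\phi(Rc,c^{-1})\,\chi_1\chi_2^{-1}(c)\,d^\times c,\qquad R\in A^\times,\\
\widehat\phi(v,w)&=\int_{A\times A}\phi(v',w')\,\psi_Q(vw'+v'w)\,dv'dw'.
\end{align*}
The Mellin transform $Z(W_\phi,\mu)=\int W_\phi(R)\mu(R)\,d^\times R$ is the Tate integral of $\phi$ against $\chi_1\mu(v)\,\chi_2\mu(w)\,|vw|^{1/2}$. Tate's functional equation gives, after meromorphic continuation in $\mu$,
\begin{equation}\label{eq-tate}
Z(W_{\widehat\phi},\mu)=\gamma(\tfrac12,\chi_1^{-1}\mu^{-1},\psi_Q)\,\gamma(\tfrac12,\chi_2^{-1}\mu^{-1},\psi_Q)\,Z(W_\phi,\omega^{-1}\mu^{-1}).
\end{equation}
Hence $W_{\widehat\phi}$ depends only on $W_\phi$, and we define $\CB_QW_\phi=W_{\widehat\phi}$. By \cite[\S\S1, 3, 5, 6]{JL}, the $W_\phi$ are the Kirillov functions of the principal series $\mathrm{Ind}(\chi_1,\chi_2)$ of $\GL_2(A)$, and $\CB_Q$ is the action of the Weyl element.

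If the $\chi_i$ are unitary, \eqref{eq-tate} shows that $\CB_Q$ preserves the norm of $L^2(A^\times)$. It also shows that
\[
\CB_QW=\mathfrak F_{\chi_1}\,\iota\,\mathfrak F_{\chi_2}(\omega^{-1}W),
\]
where $\iota W(R)=W(R^{-1})$ and $\mathfrak F_\chi W$ is $\chi|\cdot|^{1/2}$ times the Fourier transform of $\chi|\cdot|^{-1/2}W\in L^2(A)$. Twisting both $\chi_i$ by $|\cdot|^s$ conjugates $\CB_Q$ by multiplication by $|R|^s$.

Define a partial Fourier transform on $\CS(X_n)$ by
\[
\CF\Phi(x,y,v,w)=|\det y|\int_{F_n\times F^n}\Phi(x,y,v',w')\,\psi(vyw'+v'yw)\,dv'dw'.
\]
It commutes with $H_n$, and $\CF^4=1$.

\begin{proposition}\label{prop-bessel}
Let $Q$ be separable. Then $\CO(\Phi)(Q,\cdot)$ is of the form $W_\phi$, and
\[
\CO(\CF\Phi)(Q,\cdot)=\CB_Q\big(\CO(\Phi)(Q,\cdot)\big).
\]
\end{proposition}
\begin{proof}
The map $(v,w,h)\mapsto\xi_Q(v,w)h$ is a principal $A^\times$-bundle over the closed submanifold of $X_n$ on which $\det(t-M)=Q$. Here $A^\times$ is embedded diagonally in $H_n$. By (P) there is $\Theta\in\CS(A\times A\times H_n)$ with
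\[
\Phi(\xi_Q(v,w)h)=\int_{A^\times}\Theta(vc,c^{-1}w,c^{-1}h)\,d^\times c.
\]
Put $\phi=\chi_2(\epsilon_n)\int_{H_n}\Theta(\cdot,\cdot,h)\nu(h)\,dh$, with $\chi_2(\epsilon_n)$ evaluated in $F^\times$. Since $\nu(c)=\chi_1\chi_2^{-1}(c)$, formula \eqref{eq-model} gives $\CO(\Phi)(Q,\cdot)=W_\phi$. The Fourier transform of $\Theta$ in $(v,w)$ represents $\CF\Phi$ in the same way, and it produces $\widehat\phi$.
\end{proof}

Separable $Q$ are dense and orbital integrals are continuous. So $\CB_n\CO(\Phi)=\CO(\CF\Phi)$ defines a linear automorphism $\CB_n$ of $\CS(C_n)$, given over each separable $Q$ by $\CB_Q$. In the unramified case $\CB_nf_n^0=f_n^0$.

\section{The Kloosterman integrals}\label{s-kloosterman}

\subsection{Definition and convergence}
For $\varphi\in\CS(G_n\times G_n)$ and $a,b\in T_n$, put
\[
\Omega(\varphi)(a,b)=\int_{U_n\times U_n}\varphi(u_1au_1^-,\ u_2bu_2^-)\,\psi(u_1)\psi(u_1^-)\,\overline{\psi(u_2)\psi(u_2^-)}\ du_1du_1^-du_2du_2^-.
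\]
The orbits are closed, so this converges absolutely. Let $\mathcal D$ be the space of distributions on $G_n\times G_n$ with the same equivariance under $U_n\times U_n$ as these integrals. For $\Phi\in\CS(X_n)$ and $h\in H_n$ put
\[
\Phi^h(x,y)=\Phi\big((x,y,e,{}^te)h\big).
\]
For $\Lambda\in\mathcal D$, the function $h\mapsto\Lambda(\Phi^h)$ is left $U_n$-invariant. We define
\begin{equation}\label{eq-K}
\CK(\Phi)(a,b)=\int_{U_n\backslash H_n}\Omega(\Phi^h)(a,b)\,\nu(h)\,dh.
\end{equation}

\begin{lemma}\label{lem-decay}
\begin{enumerate}
\item Let $F$ be non-archimedean, and let $1_m$ be the characteristic function of $|\det x|=q^{-m}$. There are compact sets $Z_m\subset U_n\backslash H_n$, empty for $m\ll0$, such that $\Lambda(1_m\Phi^h)=0$ for all $\Lambda\in\mathcal D$ and $h\notin Z_m$.
\item For every $F$, the function $h\mapsto\Omega(\Phi^h)(a,b)$ is rapidly decreasing on $U_n\backslash H_n$. If $F$ is archimedean, the bounds are continuous seminorms in $\Phi$.
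\end{enumerate}
\end{lemma}
\begin{proof}
Write $h=(rk_1,r'k_2)$ with $r,r'\in T_n$ and $k_1,k_2$ in the standard maximal compact subgroup. Consider the $2n$ quantities
\begin{equation}\label{eq-roots}
r_i/r_{i+1},\quad r'_{i+1}/r'_i\quad(1\le i<n),\qquad r_n,\quad 1/r'_n.
\end{equation}
The ratio $\det r/\det r'$ is a monomial in them with all exponents positive.

(1) The function $\Phi$ is bi-invariant in $x$ under a principal congruence subgroup. If $\Lambda(1_m\Phi^h)\ne0$, equivariance under the simple root subgroups therefore bounds the first $2n-2$ quantities. The support of $\Phi$ in $v$ and $w$ bounds the last two. Its support in $x$ gives $|\det r/\det r'|\asymp q^{-m}$. Hence $m$ is bounded below, and for fixed $m$ each quantity is also bounded away from $0$.

(2) We may assume that $F$ is archimedean. Estimating trivially, $\Omega(\Phi^h)(a,b)$ is bounded by a seminorm of $\Phi$ times a fixed power of the norm of $(r,r')$. Multiply it by one of the first $2n-2$ quantities. By equivariance, this amounts to differentiating $\Phi$ in $x$ along a vector field from a bounded family. Multiplying by the squared modulus of $r_n$, $1/r'_n$ or $\det r'/\det r$ amounts, up to a constant, to multiplying $\Phi$ by the squared modulus of $v$, $w$ or $\det x$. All these operations are continuous on $\CS(X_n)$. The inverse of each quantity in \eqref{eq-roots} is $\det r'/\det r$ times a monomial in these quantities with nonnegative exponents. Repeating the operations gives rapid decay.
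\end{proof}

For the rest of this section $F$ is non-archimedean.

\subsection{Relative characters}
Let $\sigma$ be an irreducible generic representation of $G_n$. Fix nonzero Whittaker functionals on $\sigma$ for $(N_n,\psi)$ and on $\sigma^\vee$ for $(N_n^-,\psi^{-1})$. Write $W_u$ and $W^-_{u^\vee}$ for the Whittaker functions of $u\in\sigma$ and $u^\vee\in\sigma^\vee$. The Bessel distribution is
\[
J_\sigma(f)=\sum_uW_{\sigma(f)u}(1)\,W^-_{u^\vee}(1).
\]
Here $u,u^\vee$ run over dual bases of the vectors fixed by a small compact open subgroup. Define $J_\tau$ in the same way with $\psi^{-1}$ in place of $\psi$. Then $J_{\sigma,\tau}=J_\sigma\otimes J_\tau$ lies in $\mathcal D$. Put
\begin{align*}
Z^+(s,u,u',\phi_1)&=\int_{N_n\backslash G_n}W_u(g)W_{u'}(g)\,\phi_1(eg)\,\chi_1(\det g)|\det g|^{s+1/2}\,dg,\\
Z^-(s,u^\vee,u'^\vee,\phi_2)&=\int_{N_n^-\backslash G_n}W^-_{u^\vee}(g)W^-_{u'^\vee}(g)\,\phi_2(g^{-1}\,{}^te)\,\chi_2(\det g)^{-1}|\det g|^{-s-1/2}\,dg.
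\end{align*}
The first is a Rankin--Selberg integral for $\sigma\times\tau\chi_1$. After the substitution $g\mapsto{}^tg^{-1}$, the second is one for $\sigma\times\tau\chi_2$. By \cite[Theorem 2.7]{JPSS} they converge absolutely for $\mathrm{Re}\,s\gg0$, and each is a Laurent polynomial in $q^{-s}$ times the corresponding $L(s+\frac12,\sigma\times\tau\chi_i)$. For $\Phi=f\otimes f'\otimes\phi_1\otimes\phi_2$, the relative character is
\begin{equation}\label{eq-I}
I_{\sigma,\tau}(s,\Phi)=\sum_{u,u'}Z^+\big(s,\sigma(|\det|^sf)u,\tau(f')u',\phi_1\big)\,Z^-(s,u^\vee,u'^\vee,\phi_2).
\end{equation}
We extend it linearly to $\CS(X_n)$.

\begin{proposition}\label{prop-char}
There are functions $\varphi_m\in C_c^\infty(G_n\times G_n)$, supported on $|\det x|=q^{-m}$ and zero for $m\ll0$, such that $\CK(\Phi)=\sum_m\Omega(\varphi_m)$ and $\sum_mJ_{\sigma,\tau}(\varphi_m)q^{-ms}=I_{\sigma,\tau}(s,\Phi)$ for all $\sigma,\tau$ and $\mathrm{Re}\,s\gg0$.
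\end{proposition}
\begin{proof}
Choose $c_m\in C_c^\infty(H_n)$ with $\int_{U_n}c_m(uh)\,du=1$ on $Z_m$, taking $c_m=0$ if $Z_m$ is empty. Put $\varphi_m=1_m\int c_m(h)\nu(h)\Phi^h\,dh$. By Lemma \ref{lem-decay},
\[
\Lambda(\varphi_m)=\int_{U_n\backslash H_n}\Lambda(1_m\Phi^h)\,\nu(h)\,dh\qquad(\Lambda\in\mathcal D).
\]
This gives the first identity. For the second, we may take $\Phi$ to be a pure tensor with $|\det|$ constant on the support of $f$. The value of $J_\sigma$ on $x\mapsto|\det x|^sf(g_1^{-1}xg_2)$ is
\[
|\det g_1/\det g_2|^s\sum_uW_{\sigma(|\det|^sf)u}(g_1)\,W^-_{u^\vee}(g_2),
\]
and there is a similar formula for $J_\tau$. Summing over $m$ gives \eqref{eq-I} wherever $Z^\pm$ converge absolutely.
\end{proof}

\begin{proposition}\label{prop-standard}
The space $\CS_n^{\mathrm{Kl}}$ contains $\Omega(\varphi)$ for every $\varphi\in C_c^\infty(G_n\times G_n)$.
\end{proposition}
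\begin{proof}
We use the standard argument for the nonvanishing of Rankin--Selberg integrals. Fix a compact open subgroup $K_0$. Let $W,W'$ be arbitrary right $K_0$-invariant functions on $G_n$ that transform on the left under $N_n$ by $\psi$ and $\psi^{-1}$. Measures act on them by right translation. We claim that for $1\le j\le n$ and any quasi-character $\eta$, there are a compactly supported measure $\mu_j$ on $G_j$ and a function $\phi_j\in\CS(F_j)$, independent of $W$ and $W'$, such that
\[
\int_{N_j\backslash G_j}(\mu_jW)(g)\,W'(g)\,\phi_j(e_jg)\,\eta(\det g)\,dg=W(1)W'(1).
\]
For $j=1$, take the point mass at $1$ and let $\phi_1$ have small support near $1$. For $j>1$, take $\mu_{j-1},\phi_{j-1}$ for $\eta|\cdot|^{-1}$. Integrating over the last column of $N_j$ against the inverse Fourier transform of $\phi_{j-1}$ produces a measure $\mu_j$ with
\[
(\mu_jW)(g)=\phi_{j-1}(e_{j-1}g)\,(\mu_{j-1}W)(g)\qquad(g\in G_{j-1}).
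\]
Choose a compact open subgroup $K_1\subset G_j\cap K_0$ that fixes $\eta\circ\det$ and all the functions $\mu_jW$. With $\phi_j$ a suitable multiple of $1_{e_jK_1}$, the integral reduces to the one for $j-1$. This proves the claim.

Let $\varphi=f\otimes f'$ with $f,f'$ bi-invariant under $K_0$. The Kloosterman integrals of $f(g_1^{-1}\cdot g_2)$ and $f'(g_1^{-1}\cdot g_2)$ are functions of the above kind, both in $g_1$ and in ${}^tg_2^{-1}$. Apply the claim with $j=n$ in each variable. We obtain $\Phi=f_1\otimes f'\otimes\phi\otimes\phi'$, with $f_1$ an average of two-sided translates of $f$, such that $\CK(\Phi)=\Omega(\varphi)$.
\end{proof}

\subsection{The unramified computation}
\begin{proposition}\label{prop-unram}
In the setting of Theorem \ref{thm-main}(4), we have $\CK(\varphi\otimes1_{\fo_n}\otimes1_{\fo^n})=\sum_m\Omega(L_m*\varphi)$.
\end{proposition}
\begin{proof}
Let $K=\GL_n(\fo)$, let $\varpi$ be a uniformizer, and let $\delta$ be the modulus character of the upper Borel subgroup. For dominant $\lambda$, let $S_\lambda$ be the spherical function whose Satake transform is the Schur function $s_\lambda$.

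The left $(N_n,\psi^{\pm1})$-coinvariants of $C_c(G_n/K)$ are spanned by the classes of $1_{\varpi^\lambda K}$, and such a class vanishes unless $\lambda$ is dominant. Normalized spherical Whittaker functions satisfy $W(\varpi^\lambda)=\delta^{1/2}(\varpi^\lambda)s_\lambda$ by \cite{Shintani}. They therefore separate the coinvariants, and pairing with them shows that $1_{\varpi^\lambda K}$ and $\delta^{1/2}(\varpi^\lambda)S_\lambda$ have the same class. Transposing gives the corresponding statement for $N_n^-$ acting on the right.

In \eqref{eq-K}, use the Iwasawa representatives $h=(\varpi^\lambda,\varpi^{-\mu})$, which have weight $\delta^{-1}(\varpi^{\lambda+\mu})$. The integrality of $v$ and $w$ requires $\lambda_n,\mu_n\ge0$. Apply the preceding paragraph in both $x$ and $y$. The modulus characters cancel, and we obtain
\[
\sum_{\lambda,\mu}\chi_1(\varpi)^{|\lambda|}\chi_2(\varpi)^{|\mu|}q^{-(|\lambda|+|\mu|)/2}\ \Omega\big((S_\lambda\otimes S_\lambda)*\varphi*(S_\mu\otimes S_\mu)\big),
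\]
summed over partitions with at most $n$ parts. The Hecke algebra is commutative, so two applications of Cauchy's identity give the result.
\end{proof}

\section{Proof of the transfer theorem}\label{s-proof}

\subsection{A slice}
For $p\in F^{n-1}$ and $r\in F_{n-1}$, let $u(p)=\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$ and $u^-(r)=\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$. For $\alpha,\beta\in F^\times$, define an $H_{n-1}$-equivariant map $s_{\alpha,\beta}:X_{n-1}\to X_n$ by
\[
s_{\alpha,\beta}(x,y,v,w)=\big(u(yw)\,\diag(x,\alpha)\,u^-(vy),\ \diag(y,\beta),\ e,\ {}^te\big).
\]
We take $X_0$ to be a point and $H_0$ to be trivial. On the image of $s_{\alpha,\beta}$ we have $m_1=\alpha$ and $m_0=\beta$.

\begin{lemma}\label{lem-slice}
\begin{enumerate}
\item The map $(\alpha,\beta,\xi,h)\mapsto s_{\alpha,\beta}(\xi)h$ is a principal $H_{n-1}$-bundle over the open subset $m_0m_1\ne0$ of $X_n$.
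\item We have $\Delta^\pm(s_{\alpha,\beta}\xi)=\alpha^{n-1}\Delta^\pm(\xi)$.
\item If $\xi$ has invariants $(Q,R)$, then $s_{\alpha,\beta}\xi$ has invariants
\[
E_{\alpha,\beta}(Q,R)=\big((t-\alpha/\beta)Q-\alpha tR,\ \beta(Q-\alpha R)\big).
\]
\end{enumerate}
In particular, $E_{\alpha,\beta}$ is a bijection from $C_{n-1}$ onto the subset $m_1=\alpha$, $m_0=\beta$ of $C_n$.
\end{lemma}
\begin{proof}
(1) Take a point with $m_0=\beta\ne0$. After making $y=1$, we have $F^n=\ker v\oplus Fw$. A choice of basis of $\ker v$, which can locally be made continuously, brings $(y,v,w)$ to $(\diag(1,\beta),e,{}^te)$. Then $x_{nn}=m_1=\alpha\ne0$, so $x$ is uniquely of the form $u(p)\diag(x',\alpha)u^-(r)$. Thus the point lies in the orbit of the slice.

Suppose that $(g_1,g_2)$ takes one point of the slice to another. Then $eg_1=e$ and $g_2\,{}^te={}^te$, and $g_1^{-1}\diag(y,\beta)g_2=\diag(y',\beta)$ for some $y,y'$. These equations force $g_1,g_2\in G_{n-1}$.

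(2) Put $z=yw$. The matrix $M$ attached to $s_{\alpha,\beta}\xi$ is
\[
M_n=\begin{pmatrix}M+\alpha zv&(\alpha/\beta)z\\ \alpha v&\alpha/\beta\end{pmatrix}.
\]
For $i\ge1$, the first $n-1$ entries of $eM_n^i$ form the vector $\alpha vM^{i-1}$ plus a linear combination of $v,\dots,vM^{i-2}$. This gives the formula for $\Delta^+$. The same argument with columns gives the one for $\Delta^-$.

(3) The second invariant is $\beta\det(t-M-\alpha zv)=\beta(Q-\alpha R)$. For the first, subtract $z$ times the last row of $t-M_n$ from the other rows. The result is
\[
\begin{pmatrix}t-M&-tz\\-\alpha v&t-\alpha/\beta\end{pmatrix},
\]
whose determinant is $(t-\alpha/\beta)Q-\alpha tR$.
\end{proof}

\subsection{Descent}
Fix $\Phi\in\CS(X_n)$ and $\alpha,\beta\in F^\times$, and write $s=s_{\alpha,\beta}$. The set $m_1=\alpha$, $m_0=\beta$ is closed in $X_n$. By Lemma \ref{lem-slice}(1) and (P), there is $\Theta\in\CS(X_{n-1}\times H_n)$ such that
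\begin{equation}\label{eq-theta}
\Phi(s(\xi)h)=\int_{H_{n-1}}\Theta(\xi h_0,\ h_0^{-1}h)\,dh_0.
\end{equation}
Put $\Theta_h=\Theta(\cdot,h)$ and $\Phi'=\int_{H_n}\Theta_h\,\nu(h)\,dh\in\CS(X_{n-1})$.

\begin{proposition}\label{prop-descent}
For $a',b'\in T_{n-1}$ we have
\begin{align}
D_{\alpha,\beta}\CO(\Phi)&=\CO(\Phi'),\label{eq-descO}\\
\CK(\Phi)\big(\diag(a',\alpha),\diag(b',\beta)\big)&=|\det b'|\ \CK(\CF\Phi')(a',b').\label{eq-descK}
\end{align}
\end{proposition}
\begin{proof}
Let $\xi\in X_{n-1}$ be regular. Integrating \eqref{eq-theta} gives
\[
\int_{H_n}\Phi(s(\xi)h)\nu(h)\,dh=\int_{H_{n-1}}\Phi'(\xi h_0)\nu(h_0)\,dh_0.
\]
By Lemma \ref{lem-slice}(2), $\kappa(s\xi)=(\omega(\alpha)|\alpha|)^{n-1}\kappa(\xi)$. Together with Lemma \ref{lem-slice}(3), this proves \eqref{eq-descO}. For $n=1$ the same computation proves \eqref{eq-descK}.

Let $n\ge2$, $a=\diag(a',\alpha)$ and $b=\diag(b',\beta)$. For $h\in H_n$ put $\Phi_h(\xi)=\Phi(s(\xi)h)$, and
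\[
\Lambda(h)=|\det b'|\ \Omega\big((\CF\Phi_h)^1\big)(a',b').
\]
Substituting $p=yw'$ and $r=v'y$ in the definition of $\CF$ gives
\begin{equation}\label{eq-key}
|\det y|\,(\CF\Phi_h)^1(x,y)=\int\Phi^h\big(u(p)\diag(x,\alpha)u^-(r),\ \diag(y,\beta)\big)\,\psi(p_{n-1}+r_{n-1})\,dp\,dr.
\end{equation}
Every element of $N_n$ is uniquely $u(p)u_0$ with $u_0\in N_{n-1}$, and its character is $\psi(p_{n-1})\psi(u_0)$. The transposed statement holds for $N_n^-$. Hence $\Lambda(h)$ is the integral defining $\Omega(\Phi^h)(a,b)$, with the variables $(u_2,u_2^-)$ restricted to $U_{n-1}$.

The remaining variables $u(p')$ and $u^-(r')$ can be moved into $h$, because
\[
\big(u(p)xu^-(r),\,u(p')yu^-(r'),\,e,\,{}^te\big)=\big(u(p-p')xu^-(r-r'),\,y,\,e,\,{}^te\big)\big(u(-p'),u^-(r')\big)
\]
for $x,y\in G_n$, and the character depends only on $p-p'$ and $r-r'$. Therefore
\begin{equation}\label{eq-fold}
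\Omega(\Phi^h)(a,b)=\int\Lambda\big((u(-p'),u^-(r'))h\big)\,dp'dr'.
\end{equation}
The pairs $(u(-p'),u^-(r'))$ represent $U_{n-1}\backslash U_n$.

Since $\CF$ commutes with $H_{n-1}$, formula \eqref{eq-theta} gives
\[
\Lambda(h)=|\det b'|\int_{H_{n-1}}\Omega\big((\CF\Theta_{h_0^{-1}h})^{h_0}\big)(a',b')\,dh_0.
\]
By Lemma \ref{lem-decay}, the function $(h_0,h)\mapsto\Omega((\CF\Theta_h)^{h_0})(a',b')$ is rapidly decreasing on $(U_{n-1}\backslash H_{n-1})\times H_n$. So $\Lambda\nu$ is left $U_{n-1}$-invariant and absolutely integrable on $U_{n-1}\backslash H_n$. We may thus unfold \eqref{eq-fold}:
\begin{align*}
\CK(\Phi)(a,b)&=\int_{U_{n-1}\backslash H_n}\Lambda(h)\nu(h)\,dh\\
&=|\det b'|\int_{U_{n-1}\backslash H_{n-1}}\int_{H_n}\Omega\big((\CF\Theta_h)^{h_0}\big)(a',b')\,\nu(h_0h)\,dh\,dh_0.
\end{align*}
The last expression is the right side of \eqref{eq-descK}.
\end{proof}

We record two consequences for use in \S\ref{s-global}.

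\begin{lemma}\label{lem-lift}
Let $F$ be non-archimedean.
\begin{enumerate}
\item Given $f'\in\CS(C_{n-1})$ and $\theta\in C_c^\infty(F^\times\times F^\times)$, there is $f\in\CS(C_n)$ with $D_{\alpha,\beta}f=\theta(\alpha,\beta)f'$ for all $\alpha,\beta$.
\item If the data are unramified and $\alpha,\beta$ are units, then $D_{\alpha,\beta}f_n^0=f^0_{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose $\Theta$ such that $\CO(\Phi')=f'$. Multiply the right side of \eqref{eq-theta} by $\theta(\alpha,\beta)$. By Lemma \ref{lem-slice}(1) this defines a Schwartz function $\Phi$ supported on $m_0m_1\ne0$, and we take $f=\CO(\Phi)$. For (2), the proof of Lemma \ref{lem-slice}(1) works over $\fo$. Hence \eqref{eq-theta} holds for $\Phi_n^0$ with $\Theta=\Phi^0_{n-1}\otimes1_{H_n(\fo)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\label{ss-end}
By \eqref{eq-descO}, $D_{\alpha,\beta}$ maps $\CS(C_n)$ to $\CS(C_{n-1})$, so \eqref{eq-T} is well defined. Write $\CT_n$ for $\CT$, and let $\CT_0$ and $\CB_0$ be the identity. The definition reads
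\[
\CT_nf\big(\diag(a',\alpha),\diag(b',\beta)\big)=|\det b'|\ \CT_{n-1}\big(\CB_{n-1}D_{\alpha,\beta}f\big)(a',b').
\]
If $f=\CO(\Phi)$, then $\CB_{n-1}D_{\alpha,\beta}f=\CO(\CF\Phi')$. Induction on $n$ and \eqref{eq-descK} now give $\CT_n\CO(\Phi)=\CK(\Phi)$. In particular $\CT_n$ maps onto $\CS_n^{\mathrm{Kl}}$.

Suppose that $\CT_nf=0$. By induction and the invertibility of $\CB_{n-1}$, every $D_{\alpha,\beta}f$ vanishes. So $f$ vanishes on the dense set $m_0m_1\ne0$, and $f=0$ by continuity. This proves (1).

For (2), let $d\rho_n=dQ\,dR/|Q(0)\mathrm{Res}(Q,R)|$. Put $P=Q-\alpha R$ and $\lambda=\alpha/\beta$, so that $E_{\alpha,\beta}(Q,R)=(tP-\lambda Q,\beta P)$. The successive substitutions
\[
R\mapsto P,\qquad\alpha\mapsto\lambda,\qquad(\lambda,Q)\mapsto\lambda Q,\qquad(\beta,P)\mapsto\beta P
\]
have Jacobians $|\alpha|^{n-1}$, $|\beta|^{-1}$, $|\lambda|^{n-1}$ and $|\beta|^{n-1}$. Their product is $|\alpha|^{2n-2}/|\beta|$. The map $E_{\alpha,\beta}$ multiplies $|Q(0)|$ by $|\alpha/\beta|$. By \eqref{eq-res} and Lemma \ref{lem-slice}(2), it multiplies $|\mathrm{Res}|$ by $|\beta||\alpha|^{2n-2}$. Hence
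\[
d\rho_n=\frac{d\alpha\,d\beta}{|\alpha\beta|}\,d\rho_{n-1}.
\]
For fixed $Q$, the measure $dR/|\mathrm{Res}(Q,R)|$ is a Haar measure on $A^\times$. So $\CB_{n-1}$ preserves the norm of $L^2(\rho_{n-1})$, and
\[
\|f\|^2=\int|\alpha|^{2n-2}\,\|\CB_{n-1}D_{\alpha,\beta}f\|^2\,\frac{d\alpha\,d\beta}{|\alpha\beta|}.
\]
Iterating gives (2). Parts (3) and (4) follow from (1) and \S\ref{s-kloosterman}.\qed

\subsection{The case of $\GL_n\times\GL_{n-1}$}
Let $n\ge2$. Embed $G_n\times G_{n-1}$ in $X_n$ by $(x,y)\mapsto(x,\diag(y,1),e,{}^te)$. The proof of Lemma \ref{lem-slice}(1) shows that its $H_{n-1}$-orbits correspond to the $H_n$-orbits with $m_0=1$. The invariants are the characteristic polynomials of $xy^{-1}$ and of its upper left block of size $n-1$.

For $\varphi\in\CS(G_n\times G_{n-1})$ and $h\in H_{n-1}$, put $\varphi^h(\xi)=\varphi(\xi h)$ and
\[
\CO(\varphi)(z)=\int_{H_{n-1}}\varphi(\xi h)\kappa(\xi h)\,dh,\qquad\CK(\varphi)=\int_{U_{n-1}\backslash H_{n-1}}\Omega(\varphi^h)\,\nu(h)\,dh.
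\]
Here $\xi$ lies over $z$, and $\Omega$ is the Kloosterman integral of $G_n\times G_{n-1}$. When $\chi_1=\chi_2=|\cdot|^{-1/2}$ we have $\kappa=1$, and the $\CO(\varphi)$ are the ordinary orbital integrals of the variety $\GL_{n-1}\backslash(\GL_n\times\GL_{n-1})$. For $b_n=1$, formula \eqref{eq-T} involves only the values of $f$ on $m_0=1$.

\begin{theorem}\label{thm-corank}
For $a\in T_n$ and $b'\in T_{n-1}$ we have
\[
\CK(\varphi)(a,b')=\CT\CO(\varphi)\big(a,\diag(b',1)\big),
\]
and $\CK(\varphi)$ determines $\CO(\varphi)$. Parts (3) and (4) of Theorem \ref{thm-main} hold with the Rankin--Selberg integrals of $\GL_n\times\GL_{n-1}$, and with the $L$-factors $L(s+1,\sigma\times\tau\chi_i)$.
\end{theorem}
\begin{proof}
Let $a=\diag(a',\alpha)$. The map $s_{\alpha,1}$ identifies $X_{n-1}$ with the closed subset $x_{nn}=\alpha$ of $G_n\times G_{n-1}$. So $\Phi'=\varphi\circ s_{\alpha,1}$ is a Schwartz function. Lemma \ref{lem-slice} gives $D_{\alpha,1}\CO(\varphi)=\CO(\Phi')$. Formula \eqref{eq-key} gives
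\[
\Omega(\varphi^h)(a,b')=|\det b'|\ \Omega\big((\CF\Phi')^h\big)(a',b').
\]
The first two assertions follow from Theorem \ref{thm-main}(1) for $n-1$.

The non-archimedean arguments of \S\ref{s-kloosterman} apply with two changes. First, the last column of $N_n$ and the last row of $N_n^-$ take over the role of the variables $v$ and $w$. They give the last two bounds in Lemma \ref{lem-decay}(1), the final cutoffs in Proposition \ref{prop-standard}, and the conditions $\lambda_{n-1},\mu_{n-1}\ge0$ in Proposition \ref{prop-unram}. Second, on $T_{n-1}$ the characters $\delta^{1/2}$ of $G_n$ and $G_{n-1}$ differ by $|\det|^{1/2}$. This moves the argument of the $L$-factors from $s+\frac12$ to $s+1$.
\end{proof}

\section{A Poisson summation formula}\label{s-global}

Let $k$ be a global field and $\psi$ a nontrivial character of $\mathbb A_k/k$. At each place $v$ take quasi-characters $\chi_{1,v},\chi_{2,v}$ whose real exponents lie in $(-\frac12,\frac12)$, and which are unramified for almost all $v$. We make the following assumption.
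\begin{itemize}
\item[(A)] The character $\omega$ is trivial on $k^\times$. For every separable extension $K/k$ of degree less than $n$, the representation
\[
\pi_K=\otimes_w\mathrm{Ind}(\chi_{1,v}\circ\Nm,\ \chi_{2,v}\circ\Nm)
\]
of $\GL_2(\mathbb A_K)$ is either cuspidal or induced from two unitary Hecke characters.
\end{itemize}
This holds if $\chi_1,\chi_2$ are unitary Hecke characters. It also holds if $k$ is a function field and $\pi_k$ is unitary cuspidal, by the global Langlands correspondence and the Ramanujan conjecture proved in \cite{Lafforgue}.

Let $f=\otimes_vf_v$, with $f_v\in\CS(C_n(k_v))$ equal to $f_n^0$ for almost all $v$. Given parameters $(a_i,b_i)_{i>j}$, define functions on $C_j(k_v)$ by
\[
f_v^{(n)}=f_v,\qquad f_v^{[j]}=D_{a_{j+1},b_{j+1}}f_v^{(j+1)},\qquad f_v^{(j)}=\CB_jf_v^{[j]}.
\]
Let $C_j^\circ\subset C_j$ be the open set on which $Q$ is separable and $m_0m_1\ne0$. We call $f$ \emph{admissible} if, for each of the functions $f^{(j)}$ ($1\le j\le n$) and $f^{[j]}$ ($1\le j<n$), there is a finite place $v$ at which it has compact support in $C_j^\circ(k_v)$ for all values of the parameters.

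The space $\CS(C_j(k_v))$ contains $C_c^\infty(C_j(k_v))$, because the regular set is a product $C_j\times H_j$. Lemma \ref{lem-lift}(1) and the invertibility of the $\CB_j$ then show that each of these $2n-1$ conditions is met by some nonzero $f_v$ at any chosen finite place. The components at the other places are unrestricted.

\begin{theorem}\label{thm-global}
Assume (A), and let $f$ be admissible. Put $\CT f=\prod_v\CT f_v$. Then
\[
\sum_{z\in C_n(k)}f(z)=\sum_{a_n,b_n\in k^\times}\cdots\sum_{a_1,b_1\in k^\times}\CT f(a,b).
\]
The left side converges absolutely, and so does each of the successive sums on the right.
\end{theorem}
\begin{proof}
We begin with convergence. At an unramified place, $f_n^0$ vanishes unless $Q$ and $R$ are integral. If $|\mathrm{Res}(Q,R)|_v=q^{-d}$, then only integral $K^\pm$ with $|\Delta^+\Delta^-|_v=q^{-d}$ contribute to \eqref{eq-O}, and $|\kappa|\le1$ on them. The number of sublattices of $\fo^n$ of index $q^i$ is at most $q^{2ni}$. Hence
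\[
|f_n^0(Q,R)|\le(d+1)q^{2nd}\le|\mathrm{Res}(Q,R)|_v^{-2n-1}.
\]
At the remaining places use Lemma \ref{lem-O}. We may enlarge the exponents so that they agree at all places. The product formula then removes the resultant, and what is left is the sum of a rapidly decreasing function over a lattice.

For rational parameters, Lemma \ref{lem-lift}(2) shows that $f^{[j]}$ and $f^{(j)}$ are again pure tensors with almost all components equal to $f_j^0$. So their sums over $C_j(k)$ converge absolutely as well.

By admissibility, $f^{(j)}$ vanishes at rational points with $m_0m_1=0$. We have $\omega(\alpha)|\alpha|=1$ for $\alpha\in k^\times$, and the bijections of Lemma \ref{lem-slice} are defined over $k$. Therefore
\begin{equation}\label{eq-g1}
\sum_{C_j(k)}f^{(j)}=\sum_{a_j,b_j\in k^\times}\ \sum_{C_{j-1}(k)}f^{[j-1]}.
\end{equation}

Next we claim that for $1\le j<n$ and each $Q$,
\begin{equation}\label{eq-g2}
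\sum_Rf^{[j]}(Q,R)=\sum_Rf^{(j)}(Q,R).
\end{equation}
If $Q$ is not separable, both sides vanish by admissibility. Otherwise $A=k[t]/(Q)$ is a product of fields $K$ as in (A). By Proposition \ref{prop-bessel}, each $f_v^{[j]}(Q,\cdot)$ is a Kirillov function, and $f_v^{(j)}(Q,\cdot)$ is its translate by the Weyl element $w_0$. For almost all $v$, the integral pairs $(x,y)$ with invariant $Q$ form a single $H_j(\fo_v)$-orbit. We may then take $\phi$ in that proposition to be the characteristic function of the integral points, so $f_v^{[j]}(Q,\cdot)$ is the normalized spherical Kirillov function.

By linearity, and by continuity at the archimedean places, it suffices to treat a pure tensor and one field $K$ at a time. Let $\varphi$ be the corresponding automorphic form in $\pi_K$, with Whittaker function $W$ and constant term $\varphi_N$. Its Fourier expansion is
\[
\varphi(g)=\varphi_N(g)+\sum_{R\in K^\times}W(\diag(R,1)g).
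\]
At a finite place, a vector with compactly supported Kirillov function has zero image in the Jacquet module. Admissibility for $f^{[j]}$ and for $f^{(j)}$ therefore gives $\varphi_N(1)=\varphi_N(w_0)=0$. Now \eqref{eq-g2} is the equality $\varphi(1)=\varphi(w_0)$.

Apply \eqref{eq-g1} and \eqref{eq-g2} alternately, from $j=n$ down to $j=1$. This expresses $\sum f$ as the iterated sum of $f^{[0]}$. Finally, $f^{[0]}=\CT f(a,b)$ by \eqref{eq-T} and the product formula.
\end{proof}

\end{document}
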